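\documentclass[11pt,oneside]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,thmtools,thm-restate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\sm}{\smallsetminus}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

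\title{James Periodicity over the Integers and Free Summands of Stably Free Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the projection of Stiefel varieties $V_r(\A^n)\to V_1(\A^n)$ has a right inverse over $\Z$ whenever the James number $b_r$ divides $n$. Hence, over any commutative ring, the kernel of a unimodular row of length $n$ has a free summand of rank $r-1$ if $b_r\mid n$. For general $r$, this was known for rings containing $\bar\Q$. We go on to determine, over every nonzero commutative ring, exactly which projections $V_r(\A^n)\to V_\ell(\A^n)$ have right inverses, which answers a question of Raynaud. The main tool is an unstable form of James periodicity in the motivic homotopy category of $\Spec\Z$.
\end{abstract}

\maketitle

\section{Introduction}

All rings in this paper are commutative and have a unit. Suppose that a module $P$ over a ring $R$ satisfies
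\[ P\oplus R^\ell\cong R^n . \]
We ask how large a free summand of $P$ such an isomorphism guarantees.

The question has a geometric form. For a ring $k$, the Stiefel variety $V_r(\A^n_k)$ is the affine $k$-scheme whose $R$-points are pairs $(A,B)$, with $A$ an $n\times r$ matrix, $B$ an $r\times n$ matrix and $BA=I_r$. For $\ell<r$, keeping the first $\ell$ columns of $A$ and the first $\ell$ rows of $B$ defines a projection
\[ \rho: V_r(\A^n_k)\to V_\ell(\A^n_k). \]
To lift $(A,B)\in V_\ell(\A^n_k)(R)$ along $\rho$ is to give an injection $R^{r-\ell}\to\ker B$ together with a retraction. Therefore $\rho$ has a right inverse if and only if, for all $k$-algebras $R$, every $P$ as above has a free summand of rank $r-\ell$. This observation is due to Raynaud \cite{Raynaud}, who asked for which $(n,r,\ell)$ a right inverse exists over $\Z$.

For complex Stiefel manifolds and $\ell=1$, the answer was found by James \cite{James}, Atiyah and Todd \cite{AT}, and Adams and Walker \cite{AW}: a right inverse exists exactly when $n$ is a multiple of the James number $b_r$. Here $b_2=2$, $b_3=b_4=24$ and $b_5=2880$; the general formula is \eqref{eq:james} below. Raynaud proved that $b_r\mid n$ is necessary in the algebraic problem over fields of characteristic $0$. Sufficiency is elementary for $r=2$. Gant and Williams proved it for $r=3$ over $\Q$, and for $r=4$ over certain fields of characteristic $0$, in \cite{GW1}. They then proved it for all $r$ over $\bar\Q$ in \cite{GW2}, which is the strongest earlier result known to us. Their method is to show that an obstruction group injects into its topological counterpart, using the motivic Freudenthal theorem of \cite{ABH} and the motivic stable stems of an algebraically closed field.

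The paper has three main theorems. The first removes every hypothesis on the base from the theorem of Gant and Williams.

\begin{restatable}{theorem}{existence}\label{th:existence}
Let $2\le r\le n$ be integers such that $b_r\mid n$. Then $\rho:V_r(\A^n_\Z)\to V_1(\A^n_\Z)$ has a right inverse.
\end{restatable}

In terms of modules, it reads as follows.

\begin{corollary}\label{cor:modules}
Let $R$ be any commutative ring, and let $P$ be an $R$-module such that $P\oplus R\cong R^n$, where $n\ge 1$. If $b_r\mid n$, then $P\cong P'\oplus R^{r-1}$ for some $R$-module $P'$.
\end{corollary}

Even the case $r=3$ appears to be new. The authors of \cite{GW1} suggest that it should hold once $6$ is inverted; in fact nothing needs to be inverted.

The second theorem is a full answer to Raynaud's question. The answer does not depend on the base.

\begin{restatable}{theorem}{classification}\label{th:classification}
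Let $k$ be a nonzero commutative ring and let $1\le \ell<r\le n$ be integers. Then $\rho:V_r(\A^n_k)\to V_\ell(\A^n_k)$ has a right inverse if and only if one of the following holds:
\begin{enumerate}
\item $\ell=1$ and $b_r\mid n$;
\item $\ell=n-1$.
\end{enumerate}
\end{restatable}

We claim the ``only if'' direction as new only in positive characteristic. In characteristic $0$ it can be deduced from topology, where the case $\ell\ge2$ is due to Suter \cite{Suter}. In positive characteristic, many cases have been excluded by Raynaud \cite{Raynaud}, by Mohan Kumar and Nori (see \cite{Primozic}), by Primozic \cite{Primozic} and by Gant \cite{Gant}.

The third theorem is a by-product of the proof of the first. Write $T=\A^1/(\A^1\sm0)$.

\begin{restatable}{theorem}{periodicity}\label{th:periodicity}
Let $r\ge3$, let $n$ be a positive multiple of $b_r$, and let $a\ge1$. In the unstable pointed motivic homotopy category of $\Spec\Z$, there is an equivalence
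\[ \PP^{n+a+r-1}/\PP^{n+a-1}\simeq T^{\wedge n}\wedge\big(\PP^{a+r-1}/\PP^{a-1}\big). \]
\end{restatable}

Motivic stable stems are now understood over many more fields than the algebraically closed ones \cite{BBX,BH}. We do not use these calculations, nor any Freudenthal theorem, nor the existence of the topological right inverse. Instead we construct the right inverse in the unstable homotopy category.

The plan of the construction is classical \cite{Atiyah,AW}. One trivializes the sphere bundle of $\OO(1)^{\oplus n}$ on $\PP^{r-1}$, splits the top cell off a stunted projective space by duality, and maps that space to the Stiefel variety. To build fibre homotopy equivalences from power maps of line bundles is an idea of Adams \cite{Adams}. It was carried into motivic homotopy theory, stably and over a field, by Ananyevskiy, Elmanto, R\"ondigs and Yakerson \cite{AERY}, who name James periodicity as a future application. For duality we use a collapse map of Voevodsky \cite[\S2]{Voevodsky}.

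Our contribution is to carry out each step unstably and over $\Z$. This is possible because $b_r$ is large compared with $r$. The bundles that occur have enough trivial summands that we can add maps, reverse power maps up to a controlled degree, and fit in Voevodsky's collapse map, all without stabilizing.

\subsection{Outline}

Section \ref{sec:james} contains the arithmetic of the James numbers. In Section \ref{sec:thom}, we give a $K$-theoretic criterion for two Thom spaces to be fibrewise equivalent, and deduce Theorem \ref{th:periodicity}. Section \ref{sec:top} relates the splitting of a top cell to Stiefel varieties. Section \ref{sec:obstructions} gives obstructions to right inverses that are valid in all characteristics. Theorems \ref{th:existence} and \ref{th:classification} are proved in Section \ref{sec:application}. Appendix \ref{sec:hopf} contains a Hopf invariant argument needed in Section \ref{sec:obstructions}.

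\subsection{The base scheme}

Our base schemes $B$ are smooth, separated and of finite type over $\Z$ or over a field. We write $\HH(B)$ and $\HH_\bullet(B)$ for the unpointed and pointed motivic homotopy theories of \cite{MV}, and $[-,-]$ for pointed homotopy classes. Unions and quotients are formed in Nisnevich sheaves. Monomorphisms are cofibrations, so these are homotopy pushouts and homotopy cofibres.

The Thom space of a vector bundle $E$ on $B$ is $\Th(E)=E/(E\sm0)\in\HH_\bullet(B)$. It is the cofibre of $(E\sm 0)_+\to S^0$. If $E$ is a bundle on a smooth $B$-scheme $Y$, or can be pulled back to one, then $\Th_Y(E)$ denotes its Thom space over $Y$, regarded as a pointed space over $B$. We put $T^m=T^{\wedge m}=\A^m/(\A^m\sm0)$.

We use the following known results.

\begin{enumerate}[label=(H\arabic*)]
\item\label{H:base} Pullback $f^*$ preserves colimits and smash products, and equivalences can be detected on a Zariski cover of the base. If $f$ is smooth, then $f^*$ has a left adjoint $f_\sharp$, which satisfies smooth base change and the projection formula. If $f$ is Zariski-locally a projection $\A^d\times U\to U$, then $f_\sharp f^*\simeq\id$, so $f^*$ is fully faithful. See \cite[\S3.1]{MV} and \cite[\S4]{Hoyois}.

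\item\label{H:whitehead} Filtered colimits of motivic spaces are computed sectionwise. Hence Thom spaces are compact, and $\A^1$-homotopy sheaves commute with sequential colimits. Simplicial suspensions are $\A^1$-connected \cite[\S2, Cor.~3.22]{MV}. A map of pointed $\A^1$-connected spaces that induces isomorphisms on all $\A^1$-homotopy sheaves is an equivalence.

\item\label{H:purity} For a closed immersion $Z\subset X$ of smooth $B$-schemes with normal bundle $N$, there is an equivalence $X/(X\sm Z)\simeq\Th_Z(N)$. It is a zigzag given by deformation to the normal bundle, and is natural for maps $X'\to X$ transverse to $Z$. See \cite[\S3, Thm.~2.23]{MV} and \cite[\S3.5]{Hoyois}.

\item\label{H:AHW} For a smooth affine $\Z$-scheme $X$, pullback of the tautological bundle identifies maps $X\to\Gr_m$ in the homotopy category of $\HH(\Z)$ with isomorphism classes of rank-$m$ vector bundles on $X$ \cite[Thm.~1]{AHW}. In particular, every vector bundle on $X\times\A^1$ is pulled back from $X$.

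\item\label{H:Bass} On a connected noetherian affine scheme of Krull dimension $d$, every class in $K_0$ of rank at least $d$ is the class of a vector bundle, and a bundle of rank greater than $d$ is determined up to isomorphism by its class. These are the theorems of Serre and Bass \cite{Bass}.

\item\label{H:K} Over a field $k$, the group $\tilde K(X)=[X,\Z\times\Gr]$ is the degree-$(0,0)$ part of a multiplicative cohomology theory that represents algebraic $K$-theory on smooth schemes \cite{PPR}. The space $\Z\times\Gr$ is a special $\lambda$-ring in the homotopy category \cite[\S2]{Riou}. So $\tilde K(X)$ has natural, multiplicative, commuting Adams operations $\psi^j$, and $\psi^2\alpha\equiv\alpha^2\pmod 2$. By the projective bundle theorem, $\tilde K(\Th_Y(E))$ is a free $K_0(Y)$-module on a Thom class $U_E$, which is multiplicative in $E$. For a line bundle $M$, we have $\psi^jU_M=(1+M^{-1}+\dots+M^{-(j-1)})U_M$.
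\end{enumerate}

\section{James numbers}\label{sec:james}

The results of this section are versions of calculations in \cite{AT} and \cite{AW}. We give proofs because we need a statement about the Adams operations of complex $K$-theory, whereas Adams and Walker work with real $K$-theory.

\subsection{Definitions}

Fix $r\ge2$. For a prime $p$, let $v=v_p$ be the $p$-adic valuation. The James number is defined by
\begin{equation}\label{eq:james}
v_p(b_r)=\max\{\,s+v_p(s)\ :\ s\ge1,\ s(p-1)\le r-1\,\},
\end{equation}
where the maximum of the empty set is $0$. In particular $v_2(b_r)\ge r-1$, and
\begin{equation}\label{eq:large}
b_r\ \ge\ 3\cdot2^{r-1}\ \ge\ \max\{r^2,\,3r+2\}\qquad\text{for }r\ge3 .
\end{equation}

\begin{notation}
Put $K=\Z[x]/(x^r)$ and $L=1+x$, a unit of $K$. For a prime $p$, let $N_p\subset xK$ be the subgroup generated by the elements
\[ L^{da}-L^a,\qquad a,d\in\Z,\quad p\nmid d . \]
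Negative values of $d$ are allowed.
\end{notation}

\subsection{Relations among line bundles}

\begin{proposition}\label{pr:relations}
If $b_r\mid n$, then $nx\in N_p$ for every prime $p$.
\end{proposition}

\begin{proof}
The group $G=xK/N_p$ is finitely generated, and the classes of the elements $L^a-1$ generate it. Let $p'\ne p$ be a prime and let $d\ge r$ be a power of $p'$. Then $L^{da}-1\in p'xK$, and this element is congruent to $L^a-1$ modulo $N_p$. So $G=p'G$ for all $p'\neq p$, and $G$ is a finite $p$-group. It therefore suffices to prove that $nx\in N_p\otimes\Z_p$.

For $u\in\Z_p^\times$, let $\psi^u$ be the automorphism $L\mapsto L^u$ of $\Q_p[[x]]$. It acts on each ring $K(m)=\Z_p[x]/(x^m)$. By continuity in $u$, the group $N_p\otimes\Z_p$ contains $(\psi^u-1)xK(r)$ for all $u$.

Let $\mu$ be the group of roots of unity in $\Z_p$. Its order $q$ is $p-1$ if $p$ is odd, and $2$ if $p=2$. Put
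\[ \Tr=\sum_{\omega\in\mu}\psi^\omega,\qquad g=1+p,\qquad t=\log(1+x),\qquad \xi=\sum_{m>0,\ q\mid m}\frac{q}{g^m-1}\,\frac{t^m}{m!}. \]
Since $\psi^ut=ut$ and $x=e^t-1$, the series $\xi$ is $\mu$-invariant and
\begin{equation}\label{eq:xi}
(\psi^g-1)\xi=\Tr(x).
\end{equation}

We estimate the coefficient $\xi_j$ of $x^j$ in $\xi$. If $q\mid m$, then $v(g^m-1)=1+v(q)+v(m)$. So the term of index $m$ in $\xi$ is a $p$-adic unit times $\frac{1}{p\cdot m!}\cdot\frac{t^m}{m}$. The coefficient of $x^j$ in $t^m/m$ is $1/j$ times the coefficient of $x^{j-1}$ in the derivative $t^{m-1}/(1+x)$. The coefficient of $x^i$ in $t$ has valuation at least $-(i-1)/(p-1)$. Hence the coefficient of $x^{j-1}$ in $t^{m-1}/(1+x)$ has valuation at least $-(j-m)/(p-1)$. Finally $v(m!)\le(m-1)/(p-1)$. Altogether,
\[ v(\xi_j)\ge-1-v(j)-\frac{j-1}{p-1}. \]
As valuations are integers, we obtain
\begin{equation}\label{eq:estimate}
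v(\xi_{s(p-1)})\ge-s-v(s)\qquad\text{for all }s\ge1 .
\end{equation}

The series $z=\prod_{\omega\in\mu}(L^\omega-1)\in\Z_p[[x]]$ is $\mu$-invariant and has leading term $-x^q$. The ring of $\mu$-invariant series is $\Q_p[[t^q]]=\Q_p[[z]]$, so we may write $n\xi=\sum_{i\ge1}c_iz^i$. Then $n\xi_{qi}$ is the sum of $\pm c_i$ and a $\Z_p$-linear combination of $c_1,\dots,c_{i-1}$. By \eqref{eq:james}, \eqref{eq:estimate} and induction, $c_i\in\Z_p$ whenever $qi\le r-1$.

Suppose $p$ is odd. We have just shown that $n\xi$ defines an element of $xK(r)$. By \eqref{eq:xi},
\[ (p-1)nx\equiv\Tr(nx)=(\psi^g-1)(n\xi)\equiv0\pmod{N_p\otimes\Z_p}, \]
which proves the result in this case.

Suppose $p=2$, so that $g=3$. Put $h=\lfloor r/2\rfloor$ and work in $K(2h+1)$, which maps onto $K(r)$. The ideal $xK(2h+1)$ has a basis consisting of the $L^a-1$ with $0<|a|\le h$, and $\psi^{-1}$ permutes this basis freely. On this ideal, therefore, the invariants of $\psi^{-1}$ are the image of $\Tr$, and the kernel of $\Tr$ is the image of $\psi^{-1}-1$.

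If $r$ is odd, then $n\xi=\Tr(\eta)$ for some $\eta\in xK(2h+1)$. By \eqref{eq:xi}, the element $nx-(\psi^3-1)\eta$ lies in the kernel of $\Tr$, and the result follows.

If $r=2h$, then $n\xi=\Tr(\eta)\pm c_hx^r$ modulo $x^{r+1}$, for some $\eta\in xK(2h+1)$. Since $v(n)\ge r-1$, estimate \eqref{eq:estimate} gives $v(c_h)\ge-1-v(r)$. Since $v(3^r-1)=2+v(r)$, there is some $c\in\Z_2$ such that
\[ (\psi^3-1)(\pm c_hx^r)=\pm(3^r-1)c_hx^r=2cx^r=\Tr(cx^r). \]
So $nx-(\psi^3-1)\eta-cx^r$ lies in the kernel of $\Tr$. Reducing modulo $x^r$ completes the proof.
\end{proof}

\subsection{An integrality criterion}

\begin{proposition}[Atiyah--Todd \cite{AT}]\label{pr:AT}
Let $n\ge 1$ and $F(x)=\log(1+x)/x$. If the coefficients $u_j$ of $F^n$ are integers for all $j<r$, then $b_r\mid n$.
\end{proposition}

\begin{proof}
Fix a prime $p$. The series $\sum a_jx^j$ such that $v(a_j)\ge-j/(p-1)$ for all $j$ form a ring. Those for which all the inequalities are strict form an ideal, and $x\frac{d}{dx}$ preserves both the ring and the ideal. Modulo this ideal $F\equiv1+Z$, where $Z=(-x)^{p-1}/p$. Hence
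\[ \tfrac1n\, x(F^n)'=xF'F^{n-1}\equiv(p-1)Z(1+Z)^{n-1}. \]
We prove that $v(n)\ge s+v(s)$ for $s(p-1)<r$, by induction on $s$. We may assume $v(n)\ge s-1$, so that $\binom{n-1}{s-1}=\prod_{i=1}^{s-1}\frac{n-i}{i}$ is a $p$-adic unit. Comparing coefficients of $x^{s(p-1)}$ gives $v(s\,u_{s(p-1)}/n)=-s$. Thus $v(n)-s-v(s)=v(u_{s(p-1)})\ge0$.
\end{proof}

\section{Thom spaces over \texorpdfstring{$\Z$}{Z}}\label{sec:thom}

\subsection{Self-maps of spheres}

Fix $m\ge3$. Since $T\simeq S^1\wedge\Gm$, each factor $T$ of a smash product gives that product a cogroup structure. If there are at least two such factors, the Eckmann--Hilton argument shows that they all define the same abelian group structure on sets of maps out of the product. Postcomposition is always additive. Precomposition with a smash product of self-maps of the factors is additive provided one of the factors $T$ carries the identity map.

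Let $\Lambda=\Z[\sigma]/(\sigma^2-1)$. Send $\sigma$ to the self-map of $T^m$ that changes the sign of the first coordinate. By the previous paragraph, this defines an additive map
\[ \Lambda\to[T^m,T^m]_{\HH_\bullet(\Z)} \]
that takes products to composites. We use the same name for an element of $\Lambda$ and for its image. We will not need to know whether the map is injective or surjective.

For $d\ge1$, let $\delta_d:T\to T$ be induced by $z\mapsto z^d$, and put $d_\sigma=1+\sigma+\dots+\sigma^{d-1}$. If $\beta$ is a pointed self-map of $T$, let $\beta_{(i)}$ be the self-map of $T^m$ that applies $\beta$ to the $i$-th factor. The next lemma is well known over a field, and our proof of its last part is the usual one; compare \cite[App.~B]{EHKSY}.

\begin{lemma}\label{lem:degrees}
The following hold in $[T^m,T^m]_{\HH_\bullet(\Z)}$.
\begin{enumerate}
\item A matrix in $\GL_m(\Z)$ induces $1$ if its determinant is $1$, and $\sigma$ otherwise.
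\item The class of $\beta_{(i)}$ is independent of $i$.
\item The class of $(\delta_d)_{(i)}$ is $d_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\mathrm{SL}_m(\Z)$ is generated by elementary matrices, and these are $\A^1$-homotopic to the identity. This proves (1). Since $m\ge3$, any two of the $\beta_{(i)}$ are conjugate by an even permutation, so (2) follows.

We prove (3) by induction, the case $d=1$ being trivial. Point $\PP^1$ at $\infty$. A monic polynomial $f\in\Z[z]$ of positive degree defines a pointed map $\hat f:\PP^1\to\PP^1/(\PP^1\sm0)=T$. By linear interpolation, the class of $\hat f$ depends only on the degree of $f$. The map $\hat z$ is an equivalence, and $\widehat{z^d}=\delta_d\hat z$.

For $d\ge2$ take $f=z^{d-1}(z-1)$. Then $\hat f$ factors as
\[ \PP^1\xrightarrow{\ c\ }\PP^1/(\PP^1\sm\{0,1\})\cong T\vee T\xrightarrow{(f_0,f_1)}T, \]
where the two summands are identified with $T$ by Zariski excision, using the coordinates $z$ and $y=z-1$. The function $z^{d-1}(\tau z-1)$, on the open neighbourhood $\{\tau z\ne1\}$ of $\{z=0\}$, defines a homotopy $\A^1_+\wedge T\to T$ between $f_0$ and $-z^{d-1}$. Likewise $y(1+\tau y)^{d-1}$ defines a homotopy between $f_1$ and the identity.

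Both components of $c$ are homotopic to $\hat z$, so $c\hat z^{-1}$ is a counital comultiplication on $T$. After smashing with $T^{m-1}$, it induces the usual addition, by the Eckmann--Hilton argument. Therefore $(\delta_d)_{(1)}=\sigma\circ(\delta_{d-1})_{(1)}+1$, and (3) follows.
\end{proof}

\subsection{Fibre homotopy equivalences}

\begin{notation}\label{not:J}
Let $\PP=\PP^{r-1}_\Z$ be the scheme of lines in $\A^r$, where $r\ge 2$. Let $J$ be the scheme of idempotent $r\times r$ matrices of rank $1$, and let $\pi:J\to\PP$ send an idempotent to its image. The scheme $J$ is connected, affine and smooth over $\Z$, of Krull dimension $2r-1$.

The map $\pi$ is an affine-space bundle. The preimages $U_1,\dots,U_r$ of the standard charts of $\PP$ are isomorphic to $\A^{2r-2}_\Z$. Fix a point $o\in J(\Z)$ whose image is spanned by $(1,\dots,1)$. It lies in every $U_i$.

We write $L$ for the line bundle $\pi^*\OO(1)$. Since $([L]-1)^r=0$, this notation is compatible with a ring homomorphism $K\to K_0(J)$.
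\end{notation}

\begin{proposition}\label{pr:fibre}
Let $E$ and $E'$ be vector bundles on $J$ of rank $m\ge2r+2$. Suppose that, for every prime $p$, the class $[E]-[E']$ lies in the image of $N_p$. Then $\Th(E)\simeq\Th(E')$ in $\HH_\bullet(J)$.
\end{proposition}

\begin{proof}
By \ref{H:Bass}, every class of rank $m$ in $K_0(J)$ is represented by a vector bundle, unique up to isomorphism. Moreover, for any line bundle $M$, this bundle can be written as $\OO^2\oplus F\oplus M$, since $m-3\ge\dim J$.

\smallskip
\emph{Step 1: ideals of degrees.} Let $E_1,E_2$ be bundles of rank $m$, and choose bases for the free $\Z$-modules $o^*E_1$ and $o^*E_2$. Define
\[ D(E_1,E_2)=\{\alpha\in\Lambda\ :\ o^*f=\alpha\text{ for some }f:\Th(E_1)\to\Th(E_2)\text{ in }\HH_\bullet(J)\}. \]
Since $\OO^2$ is a summand of $E_1$, maps out of $\Th(E_1)$ form an abelian group, and $o^*$ is additive. Since $E_1$ has an automorphism of determinant $-1$, Lemma \ref{lem:degrees}(1) shows that $D(E_1,E_2)$ is stable under $\sigma$ and independent of the bases. So it is an ideal of $\Lambda$. It contains $1$ if $E_1\cong E_2$, and
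\[ D(E_1,E_2)\,D(E_2,E_3)\subset D(E_1,E_3). \]

Fix a maximal ideal $\mathfrak m\subset\Lambda$. Write $E_1\sim E_2$ if neither $D(E_1,E_2)$ nor $D(E_2,E_1)$ is contained in $\mathfrak m$. This is an equivalence relation on the classes of rank $m$ in $K_0(J)$. We claim:
\begin{equation}\label{eq:claim}
\text{if $[E_2]-[E_1]=L^{da}-L^a$, with $d\ne0$ and $|d|_\sigma\notin\mathfrak m$, then $E_1\sim E_2$.}
\end{equation}
A relation with $d<0$ is the sum of one with exponent $|d|$ and one with exponent $-1$. So it suffices to treat $d=-1$ and $d\ge1$. Put $M=L^a$. We may assume that
\[ E_1=\OO^2\oplus F\oplus M,\qquad E_2=\OO^2\oplus F\oplus M^{\otimes d}. \]
We use bases at $o$ adapted to these decompositions.

\smallskip
\emph{Step 2: the case $d=-1$.} Inversion is an isomorphism of $J$-schemes $M\sm0\to M^{-1}\sm0$. It induces a map $\gamma:\Th(M)\to\Th(M^{-1})$, whose fibre at $o$ is a self-map $\iota$ of $T$ with $\iota^2\simeq\id$. Consider
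\[ \iota\wedge\id_T\wedge\id_{\Th(F)}\wedge\gamma:\Th(E_1)\to\Th(E_2). \]
Its fibre at $o$ is $\iota_{(1)}\iota_{(m)}$, which is $(\iota^2)_{(1)}=1$ by Lemma \ref{lem:degrees}(2). So $1\in D(E_1,E_2)$, and by symmetry $1\in D(E_2,E_1)$.

\smallskip
\emph{Step 3: the case $d\ge1$.} Write $X_i=\Th(E_i)$. The $d$-th power map $M\to M^{\otimes d}$ induces $f:X_1\to X_2$, and $o^*f=d_\sigma$ by Lemma \ref{lem:degrees}(3). Thus $d_\sigma\in D(E_1,E_2)$. We must find a map in the other direction.

Let $\theta_i:X_i\to X_i$ apply $\delta_d$ to the first factor $T$, and let $X_i^\infty$ be the homotopy colimit of
\[ X_i\xrightarrow{\theta_i}X_i\xrightarrow{\theta_i}X_i\to\cdots. \]
We have $f\theta_1=\theta_2f$ as maps of sheaves, so $f$ induces a map $f^\infty:X_1^\infty\to X_2^\infty$.

This map is an equivalence. To see this, restrict to an open subscheme of $J$ on which $F$ and $M$ are trivial. There $X_1=X_2=T^m$, both $\theta_i$ are $\theta=(\delta_d)_{(1)}$, and $f=(\delta_d)_{(m)}$. By Lemma \ref{lem:degrees}(2), the maps $f$ and $\theta$ induce the same endomorphism $\theta_*$ of each $\A^1$-homotopy sheaf of $T^m$. This endomorphism becomes bijective on the colimit along $\theta_*$. Both colimits are $\A^1$-connected, so \ref{H:whitehead} and \ref{H:base} show that $f^\infty$ is an equivalence.

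Since $X_2$ is compact, the composite $X_2\to X_2^\infty\simeq X_1^\infty$ factors through a finite stage. Passing to a later stage if necessary, we obtain $g:X_2\to X_1$ and $j\ge0$ such that $fg\simeq\theta_2^{\,j}$. Then
\[ o^*(\theta_1g)=d_\sigma\circ o^*g=o^*(fg)=(d_\sigma)^j . \]
So $(d_\sigma)^j\in D(E_2,E_1)$. This proves \eqref{eq:claim}.

\smallskip
\emph{Step 4: conclusion.} The field $\Lambda/\mathfrak m$ is a finite prime field in which $\sigma=\pm1$. If $\sigma=1$ in this field, let $p$ be its characteristic; then $|d|_\sigma\equiv|d|$ is nonzero modulo $\mathfrak m$ for all $d$ prime to $p$. Otherwise let $p=2$; then $|d|_\sigma\equiv1$ for all odd $d$. In both cases \eqref{eq:claim} applies to every generator of $N_p$. The hypothesis now gives $E\sim E'$.

As $\mathfrak m$ was arbitrary, $D(E,E')=\Lambda$. Choose $f:\Th(E)\to\Th(E')$ with $o^*f=1$. On $U_i\cong\A^{2r-2}_\Z$, the bundles $E$ and $E'$ are trivial by \ref{H:Bass}. By the last part of \ref{H:base}, the restriction $f|_{U_i}$ is therefore pulled back from a self-map of $T^m$ over $\Z$. This self-map is recovered by restricting to $o\in U_i(\Z)$, so it is an equivalence. Since the $U_i$ cover $J$, the map $f$ is an equivalence.
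\end{proof}

We can now prove the periodicity theorem, which we state again.

\periodicity*

\begin{proof}
The bundles $L^{\oplus(n+a)}$ and $\OO^n\oplus L^{\oplus a}$ have rank at least $2r+2$ by \eqref{eq:large}, and their classes differ by $nx$. By Propositions \ref{pr:relations} and \ref{pr:fibre}, their Thom spaces are equivalent over $J$, and hence over $\Z$.

For $c\ge1$, the complement of $\PP^{c-1}$ in $\PP^{c+r-1}$ is the total space of $\OO(1)^{\oplus c}$ over a complementary $\PP^{r-1}$. Hence
\[ \Th_J(L^{\oplus c})\simeq\Th_\PP(\OO(1)^{\oplus c})\cong\PP^{c+r-1}/(\PP^{c+r-1}\sm\PP^{r-1})\simeq\PP^{c+r-1}/\PP^{c-1}. \]
Apply this with $c=n+a$ and with $c=a$.
\end{proof}

\section{Top cells and Stiefel varieties}\label{sec:top}

We continue to work over $\Z$, with Notation \ref{not:J}. Let $\varepsilon$ denote the first standard basis vector of $\A^r$ or of $\A^n$. Let $J_0=\pi^{-1}([\varepsilon])$, and let $j:\PP\sm[\varepsilon]\to\PP$ and $\gamma:\PP\to\Spec\Z$ be the evident maps.

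\begin{definition}
For $X\in\HH_\bullet(\PP)$, put $\Gamma X=\gamma_\sharp X$, and let $\Gamma_0X$ be the cofibre of $\gamma_\sharp j_\sharp j^*X\to\gamma_\sharp X$. We call $X$ \emph{reducible} if $\Gamma X\to\Gamma_0X$ has a right inverse up to homotopy. We call a vector bundle $E$ on $J$ \emph{reducible} if $\pi_\sharp\Th(E)$ is, that is, if
\[ \Th_J(E)\to\Th_J(E)/\Th_{J\sm J_0}(E) \]
has a right inverse up to homotopy.
\end{definition}

Reducibility of $E$ depends only on the equivalence class of $\Th(E)$ in $\HH_\bullet(J)$. If $E$ is reducible, then so is $E\oplus\OO$.

\subsection{A reducible bundle}

The construction in the next proof is that of \cite[\S2]{Voevodsky}. We repeat it because we need it over $\Z$, and need to identify its effect on the top cell without passing to cohomology.

\begin{proposition}\label{pr:collapse}
There is a reducible vector bundle $\nu$ on $J$ with $[\nu]=r^2-r[L]$.
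\end{proposition}

\begin{proof}
Let $\Pi\cong\PP^{r^2-1}$ be the projective space of $r\times r$ matrices. Let $Y=\PP\times\PP^\vee\subset\Pi$ be the locus of rank $1$, with normal bundle $N$, and let $H\subset\Pi$ be the hyperplane of trace $0$. The intersection $Z=Y\cap H$ is transverse; it is the incidence divisor, and is smooth over $\PP$. Scaling the trace to $1$ identifies $Y\sm Z$ with $J$, as a scheme over $\PP$. The fibre $\Pi_0$ of $Y\to\PP$ over $[\varepsilon]$ is the linear subspace of matrices supported in the first row. Define
\[ X=\Th_Y(N)/\Th_Z(N)\in\HH_\bullet(\PP). \]

We first show that $X$ is reducible. Apply \ref{H:purity} to $Y\subset\Pi$ and to its pullbacks to $H$, to $\Pi\sm\Pi_0$ and to $H\sm\Pi_0$. By naturality, $\Gamma X\to\Gamma_0X$ is identified with the second of the quotient maps
\[ \Pi/H\longrightarrow\Pi/\big(H\cup(\Pi\sm Y)\big)\longrightarrow\Pi/\big(H\cup(\Pi\sm\Pi_0)\big). \]
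Projection from $\Pi_0$ makes both $\Pi\sm\Pi_0$ and $H\sm\Pi_0$ into affine-space bundles over the same projective space, because the trace is surjective on matrices supported in the first row. So $H\sm\Pi_0\to\Pi\sm\Pi_0$ is an equivalence, and so is its pushout $H\to H\cup(\Pi\sm\Pi_0)$. The composite of the two quotient maps is therefore an equivalence, and $X$ is reducible.

Next we identify $\pi^*X$. Put $\tilde Y=J\times_\PP Y=J\times\PP^\vee$ and $\tilde Z=J\times_\PP Z$. The inclusion $J\subset Y$ defines a section $\Delta\subset\tilde Y$ over $J$, disjoint from the fibrewise hyperplane $\tilde Z$. Fibrewise projection from $\Delta$ makes $\tilde Y\sm\Delta$ a line bundle over $\tilde Z$, with zero section $\tilde Z$. By \ref{H:AHW}, the restriction of $N$ to this line bundle is, locally on $\tilde Z$, pulled back from $\tilde Z$. Hence $\Th_{\tilde Z}(N)\to\Th_{\tilde Y\sm\Delta}(N)$ is an equivalence over $\tilde Z$, and therefore over $J$. Now apply \ref{H:purity} to $\Delta$, embedded in the total space of $N$ over $\tilde Y$. This gives
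\[ \pi^*X\simeq\Th_{\tilde Y}(N)/\Th_{\tilde Y\sm\Delta}(N)\simeq\Th(\nu),\qquad\text{where }\nu=N|_J\oplus \mathcal T_{\PP^\vee}|_J \]
and $\mathcal T$ denotes a tangent bundle. Since $X\simeq\pi_\sharp\pi^*X$, the bundle $\nu$ is reducible.

Finally, $\mathcal T_\Pi$ is trivial on the affine space $\Pi\sm H$, which contains $J$. So the Euler sequence gives
\[ [\nu]=[\mathcal T_\Pi|_J]-[\pi^*\mathcal T_\PP]=(r^2-1)-(r[L]-1)=r^2-r[L].\qedhere \]
\end{proof}

\subsection{Homotopy right inverses}

The map $\phi$ below is a form of the classical reflection map into a Stiefel manifold. Its motivic version appears in \cite{Williams}.

\begin{proposition}\label{pr:reflection}
Let $n>r$. If $L^{\oplus(n-r)}$ is reducible, then $\rho:V_r(\A^n_\Z)\to V_1(\A^n_\Z)$ has a right inverse up to homotopy in $\HH(\Z)$.
\end{proposition}

\begin{proof}
Let $V'$ be the scheme of $n\times r$ matrices of rank $r$, and let $\rho':V'\to\A^n\sm0$ take the first column. Forgetting the matrix $B$ gives affine-space bundles $V_r(\A^n)\to V'$ and $V_1(\A^n)\to\A^n\sm0$, compatible with the projections. So it suffices to treat $\rho'$.

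Put $E=L^{\oplus(n-r)}$. A point of $E$ is a pair $(e,w)$, where $e\in J$ and $w$ is an $(n-r)\times r$ matrix with $we=w$. Let $W\subset\A^1\times E$ be the open subscheme of triples $(t,e,w)$ with $(t,w)\ne0$. Define
\[ \phi:W\to V',\qquad\phi(t,e,w)=\begin{bmatrix}I_r+(t-1)e\\ w\end{bmatrix}. \]
This matrix has rank $r$, because it sends $y+y'$, with $y\in\operatorname{im}e$ and $y'\in\ker e$, to $(ty+y',wy)$. Embed $J$ in $W$ as $\{t=1,\,w=0\}$. The map $\phi$ is constant on $J$, so it induces $\bar\phi:W/J\to V'$.

Consider the subsheaves of $W$
\[ D=\{t=1\}\cup\{w\ne0\},\qquad D'=D\cup\{e\notin J_0\}. \]
The inclusion $J\to\{t=1\}$ is the zero section of $E$. The inclusion $\{t=1\}\to D$ is a pushout of the equivalence $\{1\}\times(E\sm0)\to\A^1\times(E\sm0)$. Thus $W/J\to W/D$ is an equivalence. Zariski excision to the open subscheme $\{t\ne0\}$ gives
\[ W/D\cong\Gm\wedge\Th_J(E),\qquad W/D'\cong\Gm\wedge\big(\Th_J(E)/\Th_{J\sm J_0}(E)\big). \]
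Since $E$ is reducible, the quotient map $c:W/J\to W/D'$ has a right inverse up to homotopy.

Let $C\subset\A^n\sm0$ be the subsheaf consisting of those morphisms to $\A^n$ whose image misses the locally closed set $\{\lambda\varepsilon:\lambda\ne1\}$. The formula $(\tau,y)\mapsto\varepsilon+\tau(y-\varepsilon)$ defines a contraction $\A^1\times C\to C$. So the quotient map $q:\A^n\sm0\to(\A^n\sm0)/C$ is an equivalence.

The map $g=\rho'\phi$ is given by
\[ g(t,e,w)=\big(\varepsilon+(t-1)e\varepsilon,\ we\varepsilon\big). \]
We check that $g(D')\subset C$. Suppose that, at a field-valued point, $g(t,e,w)=\lambda\varepsilon$ with $\lambda\ne1$. Then $(t-1)e\varepsilon$ is a nonzero multiple of $\varepsilon$. So $t\ne1$, the vector $e\varepsilon$ spans $\operatorname{im}e$, and $e\in J_0$. Moreover $we\varepsilon=0$, which now forces $w=0$. Such a point lies in none of the three subschemes whose union is $D'$. Therefore $g$ induces $\bar g:W/D'\to(\A^n\sm0)/C$, and
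\begin{equation}\label{eq:factor}
q\rho'\bar\phi=\bar g\,c .
\end{equation}

It remains to find a right inverse for $\bar g$. Write points of $\A^n\sm0$ as $(t,a,b)$, with $a\in\A^{r-1}$ and $b\in\A^{n-r}$. Define a map of sheaves $\kappa:\A^n\sm0\to W/D'$ as follows. On the open subscheme $\{(a,b)\ne0\}$ it is the base point. On the open subscheme $\{t\ne0\}$ it is
\[ (t,a,b)\mapsto\Big(t,\ \begin{bmatrix}1\\ a\end{bmatrix}\varepsilon^{\mathsf T},\ b\,\varepsilon^{\mathsf T}\Big). \]
This formula carries the overlap into $\{w\ne0\}\cup\{e\notin J_0\}\subset D'$, so $\kappa$ is well defined.

Let $h$ be the endomorphism $(t,a,b)\mapsto(t,(t-1)a,b)$ of $\A^n\sm0$. Then $\bar g\kappa=qh$. Indeed, on $\{t\ne0\}$ this is the formula for $g$, and $h$ carries $\{(a,b)\ne0\}$ into $C$. The homotopy $(t,(\tau t-1)a,b)$ stays in $\A^n\sm0$ and joins $h$ to the automorphism $(t,-a,b)$. So $\bar g\kappa$ is an equivalence.

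Thus both $\bar g$ and $c$ have right inverses up to homotopy. By \eqref{eq:factor}, so does $\rho'$.
\end{proof}

\section{Obstructions in arbitrary characteristic}\label{sec:obstructions}

In this section $k$ is any field. The first argument is the $K$-theoretic one of Atiyah and Todd \cite{AT}. Algebraic $K$-theory has Adams operations integrally, so nothing is lost at the characteristic of $k$.

\begin{proposition}\label{pr:necessary}
Let $2\le r\le n$. If $\rho:V_r(\A^n_k)\to V_1(\A^n_k)$ has a right inverse, then $b_r\mid n$.
\end{proposition}

\begin{proof}
Put $Q=V_1(\A^n_k)$ and $\PP=\PP^{r-1}_k$. A right inverse gives a family of injective linear maps $\A^r\to\A^n$ parametrized by $Q$, whose first column is the standard equivalence $Q\to\A^n\sm0$. Restricting these maps to lines in $\A^r$ gives a morphism of $\PP$-schemes
\[ Q\times\PP\to E\sm0,\qquad E=\mathcal Hom(\OO(-1),\OO^n)=\OO(1)^{\oplus n}. \]
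On cofibres we obtain a map $f:\Th(\OO^n)\to\Th(E)$ in $\HH_\bullet(\PP)$, whose fibre over $[\varepsilon]$ is the identity.

Write $K_0(\PP)=\Z[y]/(y^r)$, with $y=[\OO(-1)]-1$. Since $f$ is a map over $\PP$, the induced map $f^*:\tilde K(\Th_\PP(E))\to\tilde K(\Th_\PP(\OO^n))$ is $K_0(\PP)$-linear. We have $f^*U_E=\xi\,U_{\OO^n}$ for some $\xi\in K_0(\PP)$, and restriction to $[\varepsilon]$ shows that $\xi$ has constant term $1$. Applying $\psi^2$ and using \ref{H:K}, we find
\[ (2+y)^n\xi=2^n\psi^2\xi . \]
The series $F=\log(1+y)/y$ satisfies $\psi^2F=2F/(2+y)$. Hence $\xi F^n\in\Q[y]/(y^r)$ is fixed by $\psi^2$. But $\psi^2y^i=2^iy^i+\cdots$, so only constants are fixed. Therefore $F^n=\xi^{-1}$ lies in $\Z[y]/(y^r)$, and Proposition \ref{pr:AT} applies.
\end{proof}

For $\ell\ge2$, we adapt Eckmann's observation \cite{Eckmann} that a vector cross product gives rise to a multiplication on a sphere. The vector $w$ below is part of the product formula for the split octonions, with the cross product term left out.

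\begin{proposition}\label{pr:cross}
Let $m\ge3$. Suppose that, for every $k$-algebra $R$, every module $P$ with $P\oplus R^2\cong R^m$ has a free summand of rank $1$. Then $m=3$.
\end{proposition}

\begin{proof}
Write points of $Q=V_1(\A^{m+1}_k)$ as $(a,u,a',u')$, where $a,a'$ are scalars, $u$ is a column and $u'$ a row of length $m$, and $aa'+u'u=1$. Let $q_0=(1,0,1,0)$. Let $R$ be the coordinate ring of $Q\times Q$, with coordinates $(a,u,a',u')$ and $(b,v,b',v')$. Define
\[ w=\begin{bmatrix}ab-u'v\\ a'v+bu\end{bmatrix}\in R^{m+1}, \]
and let $\mathfrak a$ be the ideal generated by the entries of $w$. On each of the axes $Q\times q_0$ and $q_0\times Q$, the vector $w$ is the standard equivalence $Q\to\A^{m+1}\sm0$. We will modify $w$ away from the axes to make it unimodular.

We have $b=a'(ab-u'v)+u'(a'v+bu)\in\mathfrak a$. It follows that $u'v\in\mathfrak a$, that $a'v\equiv0$ and that $v'v\equiv1$ modulo $\mathfrak a$. Hence $a'\in\mathfrak a$ and $u'u\equiv1$. So the matrix
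\[ \begin{bmatrix}u'\\ v'\end{bmatrix}\begin{bmatrix}u&v\end{bmatrix} \]
is unitriangular modulo $\mathfrak a$. The module $P=(R/\mathfrak a)^m/\langle u,v\rangle$ therefore satisfies $P\oplus(R/\mathfrak a)^2\cong(R/\mathfrak a)^m$. By hypothesis, there are a row $c'$ and a column $c$ over $R$ such that
\[ c'u\equiv c'v\equiv0,\qquad c'c\equiv1\pmod{\mathfrak a}. \]

Extend $c$ and $c'$ to length $m+1$ by a first entry $0$. Then $c'w=a'(c'v)+b(c'u)\in\mathfrak a^2$. The entries of $w$ generate $\mathfrak a$, so after altering $c'$ by a row with entries in $\mathfrak a$, we may assume $c'w=0$. After multiplying $c$ by $(1-a')(1-b)$, we may also assume that $c$ vanishes on both axes. Neither change affects the congruence $c'c\equiv1$, so there is a row $w'$ with $w'w=1-c'c$. Put
\[ \mu=c+(1-w'c)\,w . \]
Then $c'\mu=c'c$ and $w'\mu=1-(1-w'c)\,c'c$, whence
\[ \big(w'+(1-w'c)\,c'\big)\mu=1 . \]
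So $\mu$ is a morphism $Q\times Q\to\A^{m+1}\sm0$, and it agrees with $w$ on both axes. Proposition \ref{pr:hopf} gives $m+1\in\{1,2,4\}$, so $m=3$.
\end{proof}

\section{Application to Stiefel varieties and stably free modules}\label{sec:application}

We now assemble the proofs of the first two main theorems, repeating their statements.

\existence*

\begin{proof}
Suppose $r=2$, so that $n$ is even. Let $\Omega$ be the standard invertible alternating $n\times n$ matrix. If $BA=1$, with $A$ a column and $B$ a row, then the column $A'=\Omega B^{\mathsf T}$ and the row $B'=A^{\mathsf T}\Omega^{-1}$ satisfy $BA'=B'A=0$ and $B'A'=1$. This is the familiar right inverse.

Suppose $r\ge3$. By \eqref{eq:large}, we have $n\ge r^2$ and $n-r\ge2r+2$. Let $\nu$ be as in Proposition \ref{pr:collapse}, and put
\[ E=L^{\oplus(n-r)},\qquad E'=\nu\oplus\OO^{n-r^2}. \]
Both bundles have rank $n-r$, and $[E]-[E']=n([L]-1)$. By Propositions \ref{pr:relations} and \ref{pr:fibre}, $\Th(E)\simeq\Th(E')$ over $J$. Since $E'$ is reducible, so is $E$. By Proposition \ref{pr:reflection}, there is a map $s:V_1(\A^n_\Z)\to V_r(\A^n_\Z)$ in $\HH(\Z)$ with $\rho s\simeq\id$.

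We pass to a morphism of schemes as in \cite[\S4]{GW1}. Let $P_i=\ker B$ be the universal stably free module on $V_i(\A^n_\Z)$, so that $\rho^*P_1\cong P_r\oplus\OO^{r-1}$. By \ref{H:AHW}, the composite of $s$ with the classifying map $V_r(\A^n_\Z)\to\Gr_{n-r}$ of $P_r$ classifies a vector bundle $P'$ on $V_1(\A^n_\Z)$. Composing further with the map $\Gr_{n-r}\to\Gr_{n-1}$ that adds $\OO^{r-1}$ gives the classifying map of $P_1$, since $\rho s\simeq\id$. By \ref{H:AHW} again, $P_1\cong P'\oplus\OO^{r-1}$. This decomposition lifts the universal point of $V_1(\A^n_\Z)$ along $\rho$, and such a lift is a right inverse.
\end{proof}

Corollary \ref{cor:modules} follows, because any $P$ with $P\oplus R\cong R^n$ is the pullback of $P_1$ along a morphism $\Spec R\to V_1(\A^n_\Z)$.

\classification*

\begin{proof}
In case (1), base-change the right inverse of Theorem \ref{th:existence}. In case (2) we have $r=n$, and a right inverse exists because a stably free module of rank $1$ is isomorphic to its determinant, and hence free.

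Conversely, suppose a right inverse exists. After base change to a residue field, we may assume that $k$ is a field. If $\ell=1$, then $b_r\mid n$ by Proposition \ref{pr:necessary}. If $\ell\ge2$, put $m=n-\ell+2\ge3$. A module $P$ over a $k$-algebra $R$ with $P\oplus R^2\cong R^m$ also satisfies $P\oplus R^\ell\cong R^n$. It therefore has a free summand of rank $r-\ell\ge1$. Proposition \ref{pr:cross} gives $m=3$, that is, $\ell=n-1$.
\end{proof}

\appendix

\section{Multiplications on motivic spheres}\label{sec:hopf}

The proof below is the argument of Adams and Atiyah \cite{AA}, written for algebraic $K$-theory. The motivic Hopf invariant one problem is studied in depth in \cite{BCQ}. We include this proof to have a statement that covers every characteristic.

\begin{proposition}\label{pr:hopf}
Let $k$ be a field and $N\ge1$. Put $Q=V_1(\A^N_k)$ and $S=\A^N_k\sm0$, and let $q_0\in Q(k)$. If there is a morphism $\mu:Q\times Q\to S$ such that $\mu(-,q_0)$ and $\mu(q_0,-)$ are equivalences, then $N\in\{1,2,4\}$.
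\end{proposition}

\begin{proof}
Let $D$ be the simplicial cone on $Q$. Write the unreduced suspension of $S$ as a union of two cones, $\Sigma S=C_1\cup_SC_2$, and point it at a point of $S$. Both $\Sigma S$ and $D/Q$ are equivalent to $T^N$. Coning off one variable at a time extends $\mu$ to maps $Q\times D\to C_1$ and $D\times Q\to C_2$. Let $X$ be the space obtained by attaching $D\times D$ to $\Sigma S$ along the union of these maps, and let $\Phi:D\times D\to X$ be the characteristic map. Then $\Phi$ induces an isomorphism $D/Q\wedge D/Q\cong X/\Sigma S$.

By \ref{H:K}, the group $\tilde K(T^i)$ is infinite cyclic, and $\psi^j$ acts on it by $j^i$. The sequence
\[ 0\to\tilde K(X/\Sigma S)\to\tilde K(X)\to\tilde K(\Sigma S)\to0 \]
is exact. On the right, this is because the next term of the long exact sequence is $K_{-1}(k)=0$. On the left, the preceding term consists of the $K_1(k)$-multiples of a generator of $\tilde K(\Sigma S)$, and these extend to $X$ because the generator does. Let $\alpha\in\tilde K(X)$ lift a generator of $\tilde K(\Sigma S)$, and let $\beta$ be the image of a generator of $\tilde K(X/\Sigma S)$.

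We claim that $\alpha^2=\pm\beta$. The cones are contractible, so $\alpha$ lifts to classes $\alpha_i\in\tilde K(X/C_i)$. Their product $\alpha_1\alpha_2\in\tilde K(X/\Sigma S)$ maps to $\alpha^2$. The class $\Phi^*\alpha_1$ lives on $(D\times D)/(Q\times D)$. The inclusion of $D\times q_0$ gives an equivalence from $D/Q$ to this space. On that copy of $D/Q$, the map $\Phi$ is the equivalence $D/Q\to C_2/S=\Sigma S/C_1$ induced by $\mu(-,q_0)$. So $\Phi^*\alpha_1$ is pulled back from a generator of $\tilde K(D/Q)$ along the first projection. Similarly, $\Phi^*\alpha_2$ is pulled back from a generator along the second. Hence $\Phi^*(\alpha_1\alpha_2)$ is the external product of two generators, and it generates $\tilde K(D/Q\wedge D/Q)$. This proves the claim.

Write $\psi^2\alpha=2^N\alpha+a\beta$ and $\psi^3\alpha=3^N\alpha+b\beta$. Since $\psi^2\alpha\equiv\alpha^2\pmod2$, the integer $a$ is odd. Since $\psi^j\beta=j^{2N}\beta$, the identity $\psi^2\psi^3=\psi^3\psi^2$ gives
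\[ 3^N(3^N-1)\,a=2^N(2^N-1)\,b . \]
Thus $2^N$ divides $3^N-1$. Now $v_2(3^N-1)$ is $1$ for odd $N$ and $v_2(N)+2$ for even $N$. It follows that $N\in\{1,2,4\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams} J.~F.~Adams, \emph{On the groups $J(X)$, I}, Topology \textbf{2} (1963), 181--195.

\bibitem{AA} J.~F.~Adams and M.~F.~Atiyah, \emph{$K$-theory and the Hopf invariant}, Quart. J. Math. Oxford \textbf{17} (1966), 31--38.

\bibitem{AW} J.~F.~Adams and G.~Walker, \emph{On complex Stiefel manifolds}, Proc. Cambridge Philos. Soc. \textbf{61} (1965), 81--103.

\bibitem{AERY} A.~Ananyevskiy, E.~Elmanto, O.~R\"ondigs and M.~Yakerson, \emph{The motivic Adams conjecture}, arXiv:2310.00974.

\bibitem{ABH} A.~Asok, T.~Bachmann and M.~J.~Hopkins, \emph{On $\PP^1$-stabilization in unstable motivic homotopy theory}, arXiv:2306.04631.

\bibitem{AHW} A.~Asok, M.~Hoyois and M.~Wendt, \emph{Affine representability results in $\A^1$-homotopy theory I: vector bundles}, Duke Math. J. \textbf{166} (2017), 1923--1953.

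\bibitem{Atiyah} M.~F.~Atiyah, \emph{Thom complexes}, Proc. London Math. Soc. \textbf{11} (1961), 291--310.

\bibitem{AT} M.~F.~Atiyah and J.~A.~Todd, \emph{On complex Stiefel manifolds}, Proc. Cambridge Philos. Soc. \textbf{56} (1960), 342--353.

\bibitem{BBX} T.~Bachmann, R.~Burklund and Z.~Xu, \emph{Motivic stable stems and Galois approximations of cellular motivic categories}, arXiv:2503.12060.

\bibitem{BH} T.~Bachmann and M.~J.~Hopkins, \emph{Motivic Eilenberg--Mac Lane spaces at the characteristic}, arXiv:2611.02320.

\bibitem{BCQ} W.~Balderrama, D.~L.~Culver and J.~D.~Quigley, \emph{The motivic lambda algebra and motivic Hopf invariant one problem}, arXiv:2112.07479.

\bibitem{Bass} H.~Bass, \emph{$K$-theory and stable algebra}, Publ. Math. IH\'ES \textbf{22} (1964), 5--60.

\bibitem{Eckmann} B.~Eckmann, \emph{Stetige L\"osungen linearer Gleichungssysteme}, Comment. Math. Helv. \textbf{15} (1943), 318--339.

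\bibitem{EHKSY} E.~Elmanto, M.~Hoyois, A.~A.~Khan, V.~Sosnilo and M.~Yakerson, \emph{Motivic infinite loop spaces}, Camb. J. Math. \textbf{9} (2021), 431--549.

\bibitem{Gant} S.~Gant, \emph{The nonexistence of sections of Stiefel varieties and stably free modules}, arXiv:2509.07263.

\bibitem{GW1} W.~S.~Gant and B.~Williams, \emph{Free summands of stably free modules}, arXiv:2409.15445.

\bibitem{GW2} S.~Gant and B.~Williams, \emph{Motivic homotopy groups of spheres and free summands of stably free modules}, arXiv:2510.10033.

\bibitem{Hoyois} M.~Hoyois, \emph{The six operations in equivariant motivic homotopy theory}, Adv. Math. \textbf{305} (2017), 197--279.

\bibitem{James} I.~M.~James, \emph{Cross-sections of Stiefel manifolds}, Proc. London Math. Soc. \textbf{8} (1958), 536--547.

\bibitem{MV} F.~Morel and V.~Voevodsky, \emph{$\A^1$-homotopy theory of schemes}, Publ. Math. IH\'ES \textbf{90} (1999), 45--143.

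\bibitem{PPR} I.~Panin, K.~Pimenov and O.~R\"ondigs, \emph{On Voevodsky's algebraic $K$-theory spectrum}, Algebraic Topology, Abel Symp. \textbf{4}, Springer, 2009, 279--330.

\bibitem{Primozic} E.~Primozic, \emph{On universal stably free modules in positive characteristic}, arXiv:2103.00825.

\bibitem{Raynaud} M.~Raynaud, \emph{Modules projectifs universels}, Invent. Math. \textbf{6} (1968), 1--26.

\bibitem{Riou} J.~Riou, \emph{Algebraic $K$-theory, $\A^1$-homotopy and Riemann--Roch theorems}, J. Topol. \textbf{3} (2010), 229--264.

\bibitem{Suter} U.~Suter, \emph{Die Nicht-Existenz von Schnittfl\"achen komplexer Stiefel-Mannigfaltigkeiten}, Math. Z. \textbf{113} (1970), 196--204.

\bibitem{Voevodsky} V.~Voevodsky, \emph{Motivic cohomology with $\Z/2$-coefficients}, Publ. Math. IH\'ES \textbf{98} (2003), 59--104.

\bibitem{Williams} B.~Williams, \emph{The motivic cohomology of Stiefel varieties}, J. K-Theory \textbf{10} (2012), 141--163.

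\end{thebibliography}

\end{document}
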